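# Stochastic set packing with few queries: a (1−ε)-approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** In stochastic k-set packing, each set in a known family is active at random. We may query a bounded number of sets per element, and we want to pack almost as much as an omniscient algorithm. Blum et al. (EC 2015) obtained the ratio 2/k−ε with adaptive queries, and left open whether linearly many queries and unrestricted computation can do better. We show that one non-adaptive round with O_{k,ε}(1/p) queries per element achieves 1−ε, for every k and arbitrary weights. The result extends to element failures, and so covers kidney exchange with cycles of any bounded length. The dependence on 1/ε is polynomial without weights. With weights it is exp(poly(1/ε)), and we prove that this is necessary already for k=3.

## 1. The problem and the results

Let (V,E) be a finite hypergraph whose edges are nonempty sets of at most k vertices. Parallel edges are allowed, and each edge has a weight w_e>0. Every i∈V∪E has an independent bit X_i with known mean p_i>0. An edge e is *active* if X_e=1 and X_v=1 for all v∈e. Put

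$$p=\min_e p_e,\qquad \rho=\min_e\prod_{v\in e}p_v .$$

The usual model has no vertex failures, so ρ=1.

For Q⊆E, let opt(Q) be the expected maximum weight of a matching of active edges of Q. We seek a query set Q of small maximum degree, chosen before X is seen, with opt(Q) close to opt(E).

### Previous results

**Hypergraphs.** Blum, Dickerson, Haghtalab, Procaccia, Sandholm and Sharma [1] introduced the problem. Without weights, and with constantly many queries per vertex, they obtained the ratio 2/k−ε adaptively and (1−ε)(2/k)²/(1+2/k) non-adaptively. Motivated by three-way kidney exchange, they raised the problem of improving the ratio with O(|V|) queries and exponential time [1, §1.2]. Later general frameworks give ratios of order 1/k for weighted hypergraph matching [2] and for intersections of k matroids [3]. To my knowledge, no ratio above 2/3 was known for any k≥3, even adaptively.

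**Graphs.** For k=2, the ratio 1−ε at constant degree is due to Behnezhad, Derakhshan and Hajiaghayi [4], and with weights to Behnezhad and Derakhshan [5]. For unweighted graphs, Azarmehr et al. [6] made the degree polynomial in 1/p. Behnezhad [7] recently reached poly(1/ε)/p, using the fact that two matchings of a graph differ by alternating paths and cycles. That fact has no analogue for k≥3.

For weighted graphs at degree poly(1/p), the best ratio I know of is 0.68 [8]. With vertex failures it is 2/3 without weights and slightly above 1/2 with weights [9].

### New results

**Theorem 1.** For every k≥2 there is a constant C such that the following holds. For every instance and every ε∈(0,1/2], some Q⊆E satisfies opt(Q)≥(1−ε)opt(E) and has maximum degree at most

- (a) (W/(ερ))^C / p, if all weights lie in [1,W];
- (b) ε^{−C/ε} ρ^{−C} / p, for arbitrary weights.

The linear dependence on 1/p is necessary even for graphs [7]. The exponential in (b) cannot be avoided either.

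**Theorem 2.** There is an absolute constant c>0 such that, for every sufficiently small ε, some weighted instance with k=3, ρ=1 and p=1/2 has the following property. Every Q with opt(Q)≥(1−ε)opt(E) has maximum degree at least exp(ε^{−c}).

Theorem 1 settles the problem of Blum et al. As in their question, the resource is the number of queries. One can find Q by exhaustive search, and I do not claim polynomial running time. Even for k=2, the theorem raises the query-model ratios of [8] and [9] to 1−ε.

The theorem also handles the correlations in kidney exchange. Suppose that each patient–donor pair and each compatibility arc survives independently with probability at least p₀, and that cycles of length at most t are allowed. Encode a cycle as the set of its pairs *and its arcs*, and weight it by its length. Then k=2t, p=1 and ρ≥p₀^{2t}. So one round of (εp₀)^{−O_t(1)} tests per pair preserves a 1−ε fraction of the expected number of transplants.

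### Method

Our substitution step resembles one in the knapsack sparsifier of Dughmi, Kalayci and Liu [10]. They form groups of interchangeable items and query each group poly(1/ε)/p times beyond capacity. They then replace each missed optimal item by a queried item of its group, and charge the cases where this fails.

In a hypergraph, no two edges need be interchangeable. We therefore apply substitution to *pieces* of edges. A missed edge is cut into pieces called ports, and the group of a port consists of all edges having that port. We oversample every group and repack the released ports with queried edges.

This requires the ports of a typical edge to be released almost independently. The main new step is to choose the reference solution and the cutting together, by maximizing one potential. Optimality gives both small codegrees and the required independence.

Other ingredients are borrowed. Treating frequently used edges separately, and rescaling the others by availability probabilities, comes from [11,4]. We also use a regularity-style energy term, Marton's coupling [12], a sampling step in the style of Katz and Trevisan [13], the Rödl nibble in Kahn's fractional form [14], and the weight separation of Gupta and Peng [15].

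**Notation.** In §§2–6, O(·) hides constants depending only on k. For a vector z on edges, z(v) is its total on the edges containing v. The *codegree* of two distinct vertices is its total on the edges containing both.

## 2. Reduction to a sampling statement

**Proposition 3.** For every k there is C₀ such that the following holds. Let the weights lie in [1,W], let δ∈(0,1/2], and put n=opt(E). There are x∈[0,1]^E and 1≤L≤(W/(δρ))^{C₀} with these properties.

1. x(v)≤1 for every v, and (1−δ)n ≤ w·x ≤ n.
2. Let Q contain each edge e independently with probability q_e=min(1,Lx_e/p). Then, for every fixed G⊆E,

$$\mathbb E\,\mathrm{opt}(Q\cap G)\ \ge\ \sum_{e\in G}w_ex_e-\delta n .$$

We prove this in §§3–6.

**Proof of Theorem 1.** It suffices to obtain the ratio 1−O(ε) when ε is small and 1/ε is an integer.

*Trimming degrees.* Suppose that Q contains edges independently with probabilities at most Λx_e, where Λ≥1 and x(v)≤2 for all v. Put D=⌈12kΛ/ε⌉. Delete every edge of Q having a vertex that lies in at least D other edges of Q. The remaining degrees are at most D.

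By the Chernoff bound, an edge, given that it lies in Q, is deleted with probability at most k2^{−D}≤ε/Λ. So the expected total deleted weight is at most ε w·x. This also bounds the expected decrease in opt(Q).

*Part (a).* Apply Proposition 3 with δ=ε and G=E, trim with Λ=L/p, and fix an outcome that is at least as good as the average.

*Part (b).* Put e in band ⌊log_{1/ε} w_e⌋. For some residue modulo 1/ε, deleting the bands with that residue loses at most ε opt(E). The remaining runs of bands form classes E₁,E₂,…, from heaviest to lightest. Within a class, weights differ by a factor of at most ε^{−1/ε}. If e∈E_i, e′∈E_j and j>i, then w_{e′}≤ε^{j−i}w_e. Also

$$S:=\sum_i\mathrm{opt}(E_i)\ge(1-\varepsilon)\,\mathrm{opt}(E).$$

Given a matching in each class, delete every edge that meets an edge of the matching of a heavier class. An edge e causes deletions of weight at most kw_e(ε+ε²+…)≤2kεw_e. Hence, for all Q_i⊆E_i,

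$$\mathrm{opt}\Big(\bigcup_i Q_i\Big)\ge(1-2k\varepsilon)\sum_i\mathrm{opt}(Q_i).\tag{1}$$

Rescale each class and apply Proposition 3 with δ=ε and W=ε^{−1/ε}. Concatenating the results gives a vector x with (1−ε)S≤w·x≤S, and a random set Q.

Let G contain e∈E_j if every v∈e has x-load at most 1 from E₁∪…∪E_{j−1}. The restriction of x to G has all loads at most 2.

To bound the weight outside G, fix a vertex v whose total load exceeds 1. Let j be the first index for which E₁∪…∪E_j puts load more than 1 on v, and let ω be the least weight in E_j. The edges excluded because of v contribute at most

$$\omega(\varepsilon+\varepsilon^2+\cdots)\le 2\varepsilon\sum_{e\ni v}w_ex_e$$

to w·x. Summing over v, the edges outside G contribute at most 2kεS.

Proposition 3 and (1) now give 𝔼 opt(Q∩G)≥(1−O(ε))S. Trim Q∩G and fix a good outcome. ∎

## 3. Choosing the reference solution

Fix an instance of Proposition 3. For a sufficiently large constant B=B(k), put

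$$\gamma=\frac{\delta\rho}{BW},\qquad A=16k(2k+3)+2,\qquad c_0=\gamma,\qquad c_{\ell+1}=c_\ell^A,\qquad L=\frac1{c_{2k}}.$$

Then L obeys the claimed bound. For 0≤ℓ<2k, put θ_ℓ=2c_{ℓ+1}/γ. We will use

$$1/L\le\theta_\ell\le c_\ell^{16k(2k+3)},\qquad \max(W,1/\rho)\le1/\gamma\le1/c_\ell.\tag{2}$$

**Labels.** A *labelled edge* f is an edge e(f) together with one of two kinds of label.

- The label may be a possibly empty family of disjoint nonempty subsets of e(f), called *blocks*. The other vertices of e(f) are *loose*. The *level* of f is ℓ(f)=∑_K(2|K|−1), summed over its blocks, so ℓ(f)≤2k−1. The *ports* of f are the pairs (K,ℓ(f)), where K is a block.
- The label may be *kept*. Then ℓ(f)=2k, and f has no blocks, ports or loose vertices.

Making a loose vertex into a singleton block raises the level by one. So does merging two blocks.

**Policies.** A *policy* is a random set M of labelled edges, jointly distributed with X, whose members have pairwise disjoint, active underlying edges. Let y_f=Pr[f∈M]. Let φ_P be the indicator that P is a port of a member of M, and put

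$$a_P=\mathbb E\varphi_P=\sum_{f\text{ has port }P}y_f .$$

A labelled edge is *in use* if y_f>0, and then so are its blocks and ports.

Each block in use costs c_ℓ, where ℓ is the least level at which it is used. Each kept edge in use costs pc_{2k}. Define

$$\Psi=\sum_f\big(w_{e(f)}+\gamma\ell(f)\big)y_f+\frac{\gamma}{4k}\sum_Pa_P^2-\text{total cost}.$$

The possible vectors y form a compact polytope. The cost is a monotone function of the support of y, so it is lower semicontinuous. Therefore Ψ attains its maximum.

**Fix a maximizing policy M**, and put x_e=∑_{f: e(f)=e} y_f. Clearly x(v)≤1 and ∑_f y_f≤w·x≤n.

**Lemma 4.**

- (a) We have w·x≥(1−3kγ)n, and at most n/c_ℓ ports of level ℓ are in use.
- (b) Consider the labelled edges of a level ℓ<2k. Those with a given loose vertex have total y-mass at most θ_ℓ. So do those having two given distinct ports. Those with a given underlying edge have total y-mass at most pθ_ℓ.
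- (c) Every kept edge f in use has y_f≥p/L.

*Proof.* (a) An optimal active matching, labelled with empty families, has Ψ=n. For M, the level bonus and the quadratic term total at most 3kγn. Thus

$$(n-w\cdot x)+\text{total cost}\le3k\gamma n\le n.$$

Both terms on the left are nonnegative, and every block used at level ℓ costs at least c_ℓ.

(b) Let m be the mass in question. Relabel these edges whenever they occur. In the three cases, respectively, make the vertex a block, merge the two blocks, or use the label kept.

The level bonus rises by at least γm. The decreases of the numbers a_P total at most km, so the quadratic term falls by at most γm/2. In the first two cases only the newly formed block can become more expensive, and by at most c_{ℓ+1}. In the third case the cost rises by at most pc_{2k}≤pc_{ℓ+1}. Maximality of Ψ gives the bounds.

(c) Relabelling f with the empty family saves pc_{2k}=p/L and loses 2kγy_f≤y_f. ∎

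Part (a) proves assertion 1 of Proposition 3. The next lemma says that a short message cannot predict the ports much better than their means do. Write H for entropy in nats.

**Lemma 5.** For every finite-valued random variable Y jointly distributed with (X,M),

$$\mathbb E\sum_P\big(\mathbb E[\varphi_P\mid Y]-a_P\big)^2=O\Big(\frac W\gamma\sqrt{nH(Y)}\Big).$$

*Proof.* We turn the conditional law of M, given any value of Y, into a competing policy.

Order V∪E, and let μ_i=Pr[X_i=1 | Y,X_{<i}]. Given (X,M,Y), draw bits X′_i independently, with

$$\Pr[X_i'=1]=\begin{cases}\min(1,p_i/\mu_i)&\text{if }X_i=1,\\ (p_i-\mu_i)_+/(1-\mu_i)&\text{if }X_i=0.\end{cases}$$

Given (Y,X_{<i},X′_{<i}), the bit X′_i has mean min(μ_i,p_i)+(p_i−μ_i)₊=p_i. So X′ has the law of X and is independent of Y.

Let M′ consist of the members of M that are active under X′, and put Δ=𝔼|M∖M′|. Let U⊆V∪E be the set of vertices and edges used by M. Then X_i=1 on U, and 𝔼|U|≤(k+1)n. Each index belongs to at most one member of M. By Cauchy–Schwarz, reading 0/0 as 0,

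$$\Delta\le\mathbb E\sum_{i\in U}\Big(1-\frac{p_i}{\mu_i}\Big)_+\le\sqrt{(k+1)n}\ \Big(\sum_i\mathbb E\frac{(\mu_i-p_i)_+^2}{\mu_i}\Big)^{1/2}.$$

The binary relative entropy satisfies d(μ_i‖p_i)≥(μ_i−p_i)₊²/(2μ_i). By the chain rule, ∑_i 𝔼 d(μ_i‖p_i) is the mutual information of X and Y, which is at most H(Y). Hence Δ=O(√(nH(Y))).

Conditionally on any value of Y, the pair (X′,M′) is a policy. It uses only labelled edges that M uses, so its cost is no larger. Averaged over Y, its linear term is smaller than that of M by at most (W+2kγ)Δ. Its sum of squared port probabilities is, on average, at least

$$\mathbb E\sum_P\mathbb E[\varphi_P\mid Y]^2-2k\Delta .$$

None of these policies has larger potential than M. Therefore

$$\frac\gamma{4k}\Big(\mathbb E\sum_P\mathbb E[\varphi_P\mid Y]^2-\sum_Pa_P^2-2k\Delta\Big)\le(W+2k\gamma)\Delta .$$

The difference of the two sums is the quantity in the lemma. ∎

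## 4. Decoupling

Draw Q as in Proposition 3, independently of (X,M). By Lemma 4(c), Q contains every kept edge in use. For every other labelled edge f in use, with e=e(f), define

$$\zeta_e=\frac{\mathbf 1[e\in Q]X_e}{q_ep_e},\qquad \lambda_f=\prod_{v\text{ loose in }f}\frac{X_v}{p_v},\qquad \xi_f=\zeta_e\lambda_f .$$

All three have mean 1, and λ_f≤1/ρ. The variables ζ_e are independent of one another and of the vertex bits.

Let y_e^ℓ be the y-mass of the level-ℓ labellings of e. For ℓ<2k,

$$\zeta_ey_e^\ell\le\theta_\ell.\tag{3}$$

If q_e=1, this follows from Lemma 4(b). Otherwise ζ_e≤1/(Lx_e), and it follows from (2).

Fix ℓ<2k and 1≤r≤k, and write c=c_ℓ and θ=θ_ℓ. Let 𝒫 be the set of level-ℓ ports in use, so that N=|𝒫|≤n/c. Let F be a nonempty set of level-ℓ labelled edges in use, each with exactly r ports. List the ports of f as P₁(f),…,P_r(f). Below, h ranges over all tuples of functions h₁,…,h_r:𝒫→[−1,1].

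**Lemma 6.** For every fixed u∈[0,1]^F,

$$\mathbb E\max_h\Big|\sum_{f\in F}u_fy_f(\xi_f-1)\prod_i h_i(P_i(f))\Big|=O(c^{2k+1}n).\tag{4}$$

If r≥2, then also, for each j≤r,

$$\mathbb E\max_h\Big|\sum_{f\in F}u_fy_f\big(\varphi_{P_j(f)}-a_{P_j(f)}\big)\prod_{i\ne j}h_i(P_i(f))\Big|=O(c^{2k+1}n).\tag{5}$$

*Proof.* By multilinearity, it suffices to consider the at most 2^{kN} tuples h with values ±1.

*Proof of (4).* We use the standard fact that m centered subgaussian variables with variance proxy ν have expected maximum absolute value O(√(ν log 2m)). Split

$$\xi_f-1=(\lambda_f-1)+(\zeta_{e(f)}-1)\lambda_f .$$

For the first part, let m_v be the y-mass of the members of F in which v is loose. Then m_v≤θ and ∑_v m_v≤kn. For fixed h the sum is centered, and changing X_v changes it by at most m_v/ρ. By the bounded differences inequality, it is subgaussian with variance proxy O(θn/ρ²).

For the second part, condition on the vertex bits. The sum has the form ∑_e(ζ_e−1)t_e(h), with |t_e(h)|≤y_e^ℓ/ρ. By symmetrization, its expected maximum absolute value is at most twice that of ∑_e χ_eζ_e t_e(h), where the χ_e are independent uniform signs. Given ζ, this last sum is subgaussian with variance proxy

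$$\rho^{-2}\sum_e(\zeta_ey_e^\ell)^2\le\theta\rho^{-2}\sum_e\zeta_ey_e^\ell ,$$

by (3). The mean of this proxy is at most θn/ρ².

By Jensen's inequality, the left side of (4) is O(ρ^{−1}√(θnN)). By (2), this is O(c^{2k+1}n).

*Proof of (5).* Since r≥2, we can negate one h_i with i≠j, so the absolute value may be dropped. Let h be a maximizer, chosen as a function of M. The sum equals ∑_P(φ_P−a_P)g_P, where

$$g_P=\sum_{f:\,P_j(f)=P}u_fy_f\prod_{i\ne j}h_i(P_i(f))\in[-1,1].$$

We approximate g using only a short message. Let S contain each port of 𝒫 independently with probability s=θ^{1/(4k)}, independently of (X,M). In the sum defining g_P, retain only those f whose other r−1 ports all lie in S. Multiply by s^{−(r−1)}, truncate to [−1,1], and call the result ĝ_P.

Given h, the estimate before truncation is unbiased. Two of its terms are independent unless their labelled edges share a port other than P. For a fixed f, the labelled edges sharing such a port with f, including f itself, have mass at most kθ by Lemma 4(b). So the variance is at most kθs^{−2k}=kθ^{1/2}. Truncation can only reduce the error, and hence

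$$\mathbb E\sum_P|\hat g_P-g_P|=O(N\theta^{1/4}).$$

Now fix S. The vector ĝ is a function of Y=(h_i|_S)_{i≠j}, and H(Y)≤k|S|. By Cauchy–Schwarz and Lemma 5,

$$\mathbb E\sum_{P\in\mathcal P}(\varphi_P-a_P)\hat g_P\le\mathbb E\sum_{P\in\mathcal P}\big|\mathbb E[\varphi_P\mid Y]-a_P\big|=O\Big(\sqrt{NW/\gamma}\,(n|S|)^{1/4}\Big).$$

Average over S, using 𝔼|S|=sN, N≤n/c and W/γ≤c^{−2}. The left side of (5) is O(c^{−2}θ^{1/(16k)}n), which is O(c^{2k+1}n) by (2). ∎

## 5. Substitution: proof of Proposition 3

We use the following rounding lemma, proved in §6.

**Lemma 7.** Let γ be sufficiently small in terms of k. Let z be a fractional matching in a hypergraph with nonempty edges of size at most k, and suppose that all codegrees of z are at most γ^{k+4}. Then, for all weights u≥0, some matching has weight at least (1−O(γ)) u·z.

Fix G⊆E. Put u_f=w_{e(f)}/W if e(f)∈G, and u_f=0 otherwise. We retain the kept edges of M, release its other edges, and repack their ports.

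### A fractional replacement

Call a labelled edge in use of level ℓ<2k *good* if each of its ports has a_P≥c_ℓ². By Lemma 4(a), the labelled edges that are neither good nor kept have total mass at most ∑_ℓ(n/c_ℓ)c_ℓ²=O(γn).

For a port P of a good edge, put ψ_P=φ_P/a_P. This has mean 1 and is at most c_ℓ^{−2}. For good f, define

$$z_f=y_f\,\xi_f\prod_{P\text{ port of }f}\psi_P .$$

If z_f>0, then e(f) is queried and active. Indeed, ξ_f>0 accounts for the query, the edge bit and the loose vertices. Every block of f lies inside a member of M, so its vertices have bit 1 as well.

Write z(P) for the z-mass of the edges having port P. We claim that

$$\mathbb E[u\cdot z]\ge\sum_{f\text{ good}}u_fy_f-O(\gamma n),\qquad \mathbb E\sum_P(z(P)-1)_+=O(\gamma n).\tag{6}$$

Split the good edges into O(1) classes according to their level ℓ and number r of ports. If r=0, then 𝔼z_f=y_f and no port is loaded.

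Consider a class F with r≥1, and write c=c_ℓ. Fix a position i≤r and coefficients b∈[0,1]^F. For any function t from ports to {±1}, consider

$$\sum_{f\in F}b_fy_f\,t(P_i(f))\,\xi_f\prod_{j=1}^r\psi_{P_j(f)}.$$

First replace ξ_f by 1, using (4). Then replace the factors ψ_{P_j(f)} with j≠i by 1, one at a time, using (5). For these latter steps, write

$$\psi_P-1=c^{-2}\cdot\frac{c^2}{a_P}\,(\varphi_P-a_P),$$

and absorb the deterministic factor c²/a_P≤1 into the coefficients. In every step, each remaining port factor is c^{−2} times a function with values in [−1,1]. These functions are random, which is allowed because (4) and (5) maximize over h. Each step therefore has expected error O(c^{−2k}c^{2k+1}n)=O(γn), even after maximizing over t. We obtain

$$\mathbb E\max_t\Big|\sum_{f\in F}b_f\,t(P_i(f))\big(z_f-y_f\psi_{P_i(f)}\big)\Big|=O(\gamma n).\tag{7}$$

Taking b=u and t≡1, and summing over classes, gives the first part of (6).

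For b≡1, the maximum in (7) equals

$$\sum_P\Big|\sum_{f\in F:\,P_i(f)=P}(z_f-y_f\psi_P)\Big|.$$

Sum this over all classes and positions. For each P, the terms y_fψ_P add up to at most a_Pψ_P≤1. This gives the second part of (6).

### Cleaning

We decrease z in three steps. Each loses O(γn) of its mass in expectation.

**Step 1.** A *test set* T consists of the good edges of one level ℓ that have a given loose vertex, or that have two given distinct ports. Write y(T) and z(T) for its masses, and put Z_T=∑_{f∈T}y_fζ_{e(f)}.

Group the terms by underlying edge. By (3), Z_T is then a sum of independent variables in [0,θ_ℓ]. Its mean is y(T)≤θ_ℓ. Thus 𝔼Z_T²≤2θ_ℓ y(T), and

$$\mathbb E\big[Z_T\mathbf 1[Z_T>\sqrt{\theta_\ell}]\big]\le2\sqrt{\theta_\ell}\,y(T).$$

Set z to zero on every test set with Z_T>√θ_ℓ. By (2), we have z(T)≤c_ℓ^{−2k−1}Z_T and

$$c_\ell^{-2k-1}\sqrt{\theta_\ell}\le\sigma:=\gamma^{20k}.$$

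Each labelled edge lies in at most k² test sets, so the expected loss is O(σn). Afterwards every test set has z-mass at most σ.

**Step 2.** Set z_f=0 whenever a loose vertex of f is covered by M. There are at most k|M| covered vertices and 2k levels, so the loss is at most 2k²σ|M|.

**Step 3.** For each port P with z(P)>1, decrease z on its edges until z(P)=1. By (6), the expected loss is O(γn).

### Rounding

Form an auxiliary hypergraph whose vertices are the ports with φ_P=1 and the vertices of V not covered by M. These represent pairwise disjoint subsets of V, all disjoint from the kept edges of M. Every f with z_f>0 is the union of at most k of them, and we make it an auxiliary edge.

By Step 3, each port has load at most 1. By Step 1, each original vertex has load at most 2kσ≤1, and every codegree is at most 2kσ≤γ^{k+4}. So Lemma 7 gives an auxiliary matching of u-weight at least (1−O(γ)) u·z.

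Its underlying edges, together with the kept edges of M, form a matching of active edges of Q. Discard the edges outside G. By (6) and the cleaning bounds, the expected w-weight that remains is at least

$$W\Big(\sum_fu_fy_f-O(\gamma n)\Big)=\sum_{e\in G}w_ex_e-O(W\gamma n).$$

For large B, the error is at most δn. This proves Proposition 3. ∎

## 6. Proof of the rounding lemma

Lemma 7 is a quantitative form of a known theorem [14]. We include a nibble proof for completeness.

Let α(σ) be the largest number in [0,1] such that every instance with codegrees at most σ has a matching of weight at least α(σ) u·z. We show that, for σ≤γ⁴,

$$1-\alpha(\sigma)\le(1-\gamma)\big(1-\alpha(e^{\gamma k}\sigma)\big)+O(\gamma^2).\tag{8}$$

Starting from σ=γ^{k+4}, we may apply (8) a total of ⌈γ^{−1}ln(1/γ)⌉ times. This gives 1−α(γ^{k+4})=O(γ), as required.

To prove (8), add singleton edges of weight zero so that every vertex has load exactly 1. Mark each edge f independently with probability 1−e^{−γz_f}. Select the marked edges that meet no other marked edge. Each f is selected with probability at least (γ−O(γ²))z_f.

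Say that a vertex set *survives* if it meets no marked edge. For a set S of at most 2k vertices, the edges meeting S have z-mass between |S|−O(σ) and |S|. So S survives with probability between e^{−γ|S|} and (1+O(σ))e^{−γ|S|}. Put

$$z'_f=z_f\,e^{\gamma(|f|-1)}\,\mathbf 1[f\text{ survives}].$$

Then 𝔼z′_f≥e^{−γ}z_f, and the codegrees of z′ are at most e^{γk}σ.

Fix v∈f and condition on f surviving. The edges through v that meet f in another vertex contribute O(σ) to z′(v). Every other edge g through v has conditional survival probability at most (1+O(σ))e^{−γ(|g|−1)}. So the conditional mean of z′(v) is at most 1+O(σ).

The marks of the edges disjoint from f remain independent. Changing the mark of such an edge h changes z′(v) by at most

$$d_h=e^{\gamma k}\sum_{g\ni v,\ g\cap h\ne\emptyset}z_g=O(\sigma).$$

Also ∑_h z_hd_h=O(1). By the Efron–Stein inequality, the conditional variance is at most ∑_h γz_hd_h²=O(σ). Consequently

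$$\mathbb E[(z'(v)-1)_+\mid f\text{ survives}]=O(\sqrt\sigma)=O(\gamma^2).$$

Now put z″_f=z′_f/max(1, max_{v∈f}z′(v)). This is a fractional matching on the surviving edges. It satisfies z″_f≥z′_f(1−∑_{v∈f}(z′(v)−1)₊). Since z′_f is constant given that f survives,

$$\mathbb Ez''_f\ge(1-\gamma-O(\gamma^2))z_f.$$

Apply the definition of α to z″ on the surviving edges, and add the selected edges. Taking expectations gives

$$\alpha(\sigma)\ge\gamma+(1-\gamma)\,\alpha(e^{\gamma k}\sigma)-O(\gamma^2),$$

which is (8). ∎

## 7. The lower bound: proof of Theorem 2

We let d random bits decide which of 2^d induced matchings can be used. The graph is a Ruzsa–Szemerédi-type construction, related to that of [16]. The bits are transmitted by the classical simulation of NOR gates by independent sets.

**Payoff edges.** Let d be large, let m be a power of two with 2d<m≤4d, and put N=m^d. Create vertices a_y and b_y for y∈ℤ_m^d. For each s∈{±1}^d, add the edges

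$$J_s=\{\,a_yb_{y+s}:\ \langle y,s\rangle\equiv0\pmod m\,\},$$

each of weight 1. The J_s are pairwise edge-disjoint matchings of size N/m.

Call a_y *s-free* if ⟨y,s⟩≡0, and call b_y *s-free* if ⟨y,s⟩≡d. Both ends of every edge of J_s are s-free. If both ends of an edge of J_{s′} are s-free, then ⟨s′,s⟩≡d, which forces s′=s because m>2d.

**The circuit.** Iterated addition is in NC¹. So, for each of the 2N payoff vertices, the predicate "this vertex is not s-free" has a formula of size d^{O(1)} in the bits of s, made of NOT gates and two-input NOR gates.

Feed the leaves of all these formulas from d input nodes, through binary trees of NOT gates of even depth O(d log d), with unused branches removed. Every node then has at most three incident wires. A non-input node is true exactly when all its predecessors are false.

Make each wire a vertex, identifying the output wire of each formula with its payoff vertex. Make each node a hyperedge consisting of its incident wires. The weight of a node is the number of directed paths from it to output wires. Thus a formula root has weight 1, and every other node weighs as much as its successors together.

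Every formula gate has weight 1, and every level of the trees has total weight at most Nd^{O(1)}. So all nodes together weigh at most Nd^{O(1)}, and opt(E)≤Nd^{O(1)}.

Each input edge is active with probability 1/2, and an input is true when its edge is active. This defines a uniformly random s. All other edges are always active.

**Optimal matchings.** Let T(s) be the total weight of the true nodes. The true nodes together with J_s form an active matching of weight T(s)+N/m.

We claim that every active matching contained in Q has weight at most T(s)+|Q∩J_s|. Start from such a matching, and process the true nodes in topological order. If the current node is absent, insert it and delete the edges that meet it.

No predecessor of the current node is present. Indeed, each predecessor is false, so it is either an inactive input or meets a true node that is already present. Thus we delete only successors, which are false, or at most one payoff edge in the case of a root. The weight never decreases.

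At the end, the matching consists of all the true nodes and some of the original payoff edges. These payoff edges have both ends s-free, so they lie in Q∩J_s. This proves the claim.

**Conclusion.** If Q has maximum degree D, it contains at most DN payoff edges. Hence

$$\mathrm{opt}(E)-\mathrm{opt}(Q)\ge\frac Nm-\frac{DN}{2^d}.$$

If D≤2^d/(8d), this loss is at least N/(2m), which is at least d^{−C₁}opt(E) for an absolute constant C₁. Choose the largest d with d^{−C₁}>ε. Then the ratio 1−ε requires D>2^d/(8d). For small ε, this is at least exp(ε^{−c}), where c=1/(2C₁). ∎
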